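# Hopf algebras of upper motives and the complete motivic decomposition of generalized Severi–Brauer varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a finite Hopf algebra to every projective homogeneous variety $Y$ of inner type. It computes the canonical $p$-dimension of $Y$ and the multiplicity of every shift of the upper motive of $Y$ in any other such variety. We deduce that a field extension preserves the motivic decompositions of the flag varieties of a group exactly when it preserves their canonical $p$-dimensions. We then compute these Hopf algebras for all semisimple groups of inner type A. This gives the complete motivic decomposition and the canonical $p$-dimension of every product of generalized Severi–Brauer varieties. In particular, we prove De Clercq's rigidity conjecture and answer his "type 0" question negatively.

## 1. Introduction

Fix a field $F$ and a prime $p$. Chow groups $\mathrm{Ch}$ and Chow motives have coefficients in $\mathbb F=\mathbb F_p$, with the conventions of [EKM]. A *flag variety* is a projective homogeneous variety under a semisimple group $G$ of inner type. Its *upper motive* $U(Y)$ is the indecomposable summand of $M(Y)$ with $\mathrm{Ch}^0\neq0$.

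### Previous results

Karpenko [K1] proved that the motive of a $G$-flag variety is a sum of shifts of upper motives of $G$-flag varieties. He pointed out that the multiplicities and shifts were unknown, even for $G=\mathrm{PGL}_1(D)$.

For the variety of Borel subgroups, the upper motive is described by the $J$-invariant of Petrov, Semenov and Zainoulline [PSZ]. Petrov and Semenov [PS] interpreted this invariant as a Hopf algebra and gave a criterion for that particular upper motive to occur in another flag variety.

Let $D$ be a central division algebra of degree $p^n$. Let $\mathrm{SB}_k(D)$ be the variety of its right ideals of reduced dimension $k$, and put $U_l=U(\mathrm{SB}_{p^l}(D))$.

* Zhykhovich [Zh] determined the multiplicities of the shifts of $U_0$ in $M(\mathrm{SB}_{p^k}(D))$.
* De Clercq [DC, Conjecture 1] conjectured that motivic decompositions of the Severi–Brauer varieties of a division algebra are unchanged by extensions over which the algebra remains division. In the $p$-primary case he proved this for $\mathrm{SB}_p$ and $\mathrm{SB}_4$.
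* He also asked [DC, Question 1] whether $\mathrm{SB}_{p^k}(D)$ is always *of type 0*, meaning that only $U_k$ and shifts of $U_0$ occur in its motive. Both problems also appear in [Zh].

The canonical $p$-dimension $\mathrm{cdim}_p$ was known for one generalized Severi–Brauer variety [K1] and for products of classical ones [KM]. For general products there was a criterion for it to equal the dimension [K4].

### New results

Write $N(X)$ for $\mathrm{Ch}(X)$ modulo numerical equivalence, graded by codimension. For a flag variety $Y$, put
$$\omega_Y(X)=N(X_{F(Y)}).$$
Call an element of $\omega_Y(X)$ *rational* if it comes from $\mathrm{Ch}(X)$. Let $H_Y$ be the quotient of $\omega_Y(Y)$ by the ideal generated by the rational elements of positive degree.

**Theorem A.** *Let $Y$ be a flag variety.*

1. *$H_Y$ is a finite-dimensional connected graded commutative Hopf algebra. It coacts on the ring $\omega_Y(X)$ for every flag variety $X$, compatibly with all correspondences over $F$.*
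2. *$\omega_Y(U(Y))\cong H_Y$ as graded comodules.*
3. *The top degree of $H_Y$ is $d=\mathrm{cdim}_pY$, and $\dim H_Y^d=1$.*
4. *Let $M$ be a summand of the motive of a flag variety. The multiplicity of $U(Y)(i)$ in $M$ is the rank of the component*
$$\textstyle\int:\ \omega_Y^{i+d}(M)\longrightarrow \omega_Y^i(M)\otimes H_Y^d\cong\omega_Y^i(M)$$
*of the coaction.*

By Borel's structure theorem, $H_Y\cong\mathbb F[z_1,\dots,z_s]/(z_i^{p^{j_i}})$ as an algebra. Hence $\mathrm{cdim}_pY=\sum_i(p^{j_i}-1)\deg z_i$. For the Borel variety this is the algebra of [PS]. Theorem A thus extends the $J$-invariant to all upper motives.

**Theorem B (rigidity).** *Let $G$ be semisimple of inner type and let $E/F$ be a field extension. The following are equivalent.*

1. *The complete motivic decomposition of every $G$-flag variety remains complete over $E$.*
2. *$\mathrm{cdim}_pY_E=\mathrm{cdim}_pY$ for every $G$-flag variety $Y$.*

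Now let $G=\prod_{i=1}^m\mathrm{PGL}_1(A_i)$, where the $A_i$ are central simple algebras. We assume that their indices are powers of $p$. This can be arranged by an extension of degree prime to $p$. Such an extension preserves $\mathrm{cdim}_p$, so by Theorem B nothing is lost.

Let $\mathbf q=(q_1,\dots,q_m)$ be a tuple of powers of $p$ with $q_i\mid\deg A_i$. For $\lambda\in\mathbb Z_{\ge0}^m$ put
$$Y_{\mathbf q}=\prod_i\mathrm{SB}_{q_i}(A_i),\qquad A^\lambda=\bigotimes_iA_i^{\otimes\lambda_i},\qquad w(\lambda)=\operatorname{ind}(A^\lambda)\prod_i\frac{q_i}{\gcd(q_i,\lambda_i)}.$$

Call $\mathbf q$ *saturated* if each $A_i$ has index exactly $q_i$ over $F(Y_{\mathbf q})$. This is a numerical condition, by the index reduction formula [MPW]:
$$\operatorname{ind}(A_j)_{F(Y_{\mathbf q})}=\min_\lambda\ \operatorname{ind}(A_j\otimes A^\lambda)\prod_i\frac{q_i}{\gcd(q_i,\lambda_i)}.$$

Given a $G$-flag variety $Y$, put $q_i=\operatorname{ind}(A_i)_{F(Y)}$. Then $Y$ and $Y_{\mathbf q}$ admit rational maps to each other. So $\mathbf q$ is saturated, and the two varieties have the same upper motive and the same $\mathrm{cdim}_p$. The distinct upper motives of $G$ are therefore the $U(Y_{\mathbf q})$ with $\mathbf q$ saturated.

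In $\mathbb F[x_1,\dots,x_m]$, with each $x_i$ primitive of degree $1$, put $x_\lambda=\sum\lambda_ix_i$. Let $\mathrm{Fl}(\mathbf b)$ be the split variety of flags whose successive quotients have dimensions $\mathbf b=(b_1,b_2,\dots)$.

**Theorem C (inner type A).** *Let $\mathbf q$ be saturated. Choose $\lambda^1,\dots,\lambda^m$ forming a basis modulo $p$, with $\sum_kw(\lambda^k)$ minimal.*

1. *We have*
$$H_{Y_{\mathbf q}}=\mathbb F\big[x_1^{q_1^2},\dots,x_m^{q_m^2}\big]\Big/\Big(x_{\lambda^1}^{w(\lambda^1)},\dots,x_{\lambda^m}^{w(\lambda^m)}\Big),\qquad \mathrm{cdim}_pY_{\mathbf q}=\sum_kw(\lambda^k)-\sum_iq_i^2.$$
2. *Let $X=\prod X_i$, where $X_i$ is the variety of flags of right ideals of $A_i$ whose successive quotients have reduced dimensions $\mathbf a_i$. Then $\omega_{Y_{\mathbf q}}(X)=0$ unless $q_i$ divides all entries of $\mathbf a_i$ for every $i$. In that case*
$$\omega_{Y_{\mathbf q}}(X)=\bigotimes_i\mathrm{Ch}\big(\mathrm{Fl}(\mathbf a_i/q_i)\big).$$
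*The Chern roots $h_{ij}$ of the dual tautological bundles on the $i$-th factor have degree $q_i^2$. The coaction is the substitution $h_{ij}\mapsto h_{ij}+x_i^{q_i^2}$.*

Together with Theorem A(4), this determines all multiplicities and shifts in inner type A from the numbers $\operatorname{ind}A^\lambda$.

For one division algebra the answer is as follows. For $1\le s\le r$, let $m_j(s,r)$ be the rank over $\mathbb F_p$ of the matrix with entries
$$\det\left[\binom{\alpha_a+s-a}{\beta_b+s-b}\right]_{1\le a,b\le s}.\tag{1}$$
Its rows and columns are indexed by the partitions $\alpha$ and $\beta$ in the $s\times(r-s)$ rectangle with $|\alpha|=j+r-1$ and $|\beta|=j$.

**Theorem D.** *Let $D$ be a central division algebra of degree $p^n$. For $1\le k\le p^n$, the complete decomposition of $\mathrm{SB}_k(D)$ is*
$$M(\mathrm{SB}_k(D))\cong\bigoplus_{l=0}^{v_p(k)}\ \bigoplus_{j\ge0}\ U_l\big(p^{2l}j\big)^{\oplus\, m_j(k/p^l,\;p^{n-l})}.$$

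**Corollary E.**

1. *De Clercq's conjecture holds. If a central division algebra of any degree remains division over $E$, then the complete motivic decompositions of all its flag varieties, with coefficients in any finite field, remain complete over $E$.*
2. *Let $D$ be as in Theorem D and let $0\le l<k<n$. A shift of $U_l$ occurs in $M(\mathrm{SB}_{p^k}(D))$ if and only if $p^{k-l}\neq2$. Thus, for $k<n$, the variety $\mathrm{SB}_{p^k}(D)$ is of type 0 exactly when $k\le1$ or $p^k=4$.*

The functor $\omega_Y$ is a functorial form of the Tate trace of De Clercq and Quéguiner-Mathieu [DQ], and is closely related to Vishik's isotropic realization [V]. Theorem A is modelled on [PS] and on Broué's description of $p$-permutation modules through the Brauer quotient [B]. The idea of bounding rational cycles by $K$-theory, used in §5, comes from [KM].

## 2. Numerical Chow groups

A variety is *isotropic* if it has a zero-cycle of degree prime to $p$, and *anisotropic* otherwise. A smooth projective variety $Z$ is isotropic over $F(Y)$ exactly when there is a correspondence $Y\rightsquigarrow Z$ of multiplicity $1$. Such correspondences compose. Two flag varieties are *equivalent* if each is isotropic over the function field of the other.

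The number $\mathrm{cdim}_pY$ is the least dimension of a closed subvariety $Z\subset Y$ that is isotropic over $F(Y)$.

We use the following results from [K1, Corollaries 2.2, 2.6, 2.15 and Theorem 3.5].

* **(U1)** The Krull–Schmidt theorem holds for summands of motives of flag varieties. An endomorphism of an indecomposable summand is invertible or nilpotent.
* **(U2)** Every indecomposable summand of the motive of a product of $G$-flag varieties is a shift of $U(Y)$ for some $G$-flag variety $Y$.
* **(U3)** $U(Y)\cong U(Y')$ if and only if $Y$ and $Y'$ are equivalent. In particular, $U(Y)=\mathbb F$ if $Y$ is isotropic.

For $X$ smooth and projective, $N(X)$ is the quotient of $\mathrm{Ch}(X)$ by the kernel of the pairing $(a,b)\mapsto\deg(ab)\in\mathbb F$. By the projection formula, products, pullbacks and pushforwards descend to $N$. So $N$ extends to a contravariant additive functor on motives.

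**Lemma 1.** *Let $X$ be a product of $G$-flag varieties over a field $K$.*

1. *$N(X)$ is finite-dimensional, and $N(X\times X')=N(X)\otimes N(X')$ for every smooth projective $X'$.*
2. *If all anisotropic $G$-flag varieties remain anisotropic over $L/K$, then scalar extension induces an isomorphism $N(X)\to N(X_L)$.*

*Proof.* By (U2) and (U3), $M(X)=T\oplus M'$, where $T$ is a sum of Tate motives and $M'$ is a sum of shifted summands of motives of anisotropic $G$-flag varieties $Z$. Each $Z\times X'$ is anisotropic, so $N(Z\times X')=0$. Hence $N(M'\otimes M(X'))=0$, which gives (1). In (2) we also have $N(M'_L)=0$, so both groups are identified with $\mathrm{Ch}(T)$. ∎

## 3. Proof of Theorem A

Put $K=F(Y)$, $\omega=\omega_Y$ and $R=\omega(Y)$. The generic point of $Y$ gives a point $\eta\in Y(K)$. Hence $R^0=\mathbb F$, and $\varepsilon=\eta^*:R\to\mathbb F$ is the augmentation.

Let $B\subset R$ be the subring of rational elements. A superscript $+$ denotes the part of positive degree. Let $\pi:R\to H=R/B^+R$ be the projection. For a flag variety $X$, let
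$$\Gamma(X)\subset\omega(X\times Y)=\omega(X)\otimes R$$
be the subring of rational elements.

### 3.1. A basis of rational cycles

The map $1\otimes\varepsilon:\Gamma(X)\to\omega(X)$ is surjective, because it is induced by the restriction $\mathrm{Ch}(X\times Y)\to\mathrm{Ch}(X_K)$ to the generic fibre.

**Lemma 2.** *Let $(a_i)$ be a homogeneous basis of $\omega(X)$, with homogeneous lifts $\tilde a_i\in\Gamma(X)$. Then $(\tilde a_i)$ is an $R$-basis of $\omega(X)\otimes R$ and a $B$-basis of $\Gamma(X)$.*

*Proof.* The first claim holds because $R^+$ is nilpotent.

Let $(a_j')$ be the dual basis for the degree pairing, with lifts $\tilde a'_j\in\Gamma(X)$. The elements $g_{ij}=(\mathrm{pr}_Y)_*(\tilde a_i\tilde a'_j)$ lie in $B$ and satisfy $\varepsilon(g_{ij})=\delta_{ij}$. So the matrix $(g_{ij})$ is invertible over $B$.

If $c=\sum r_i\tilde a_i$ is rational, then $\sum_ir_ig_{ij}=(\mathrm{pr}_Y)_*(c\,\tilde a_j')\in B$ for all $j$. Therefore all $r_i$ lie in $B$. ∎

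In particular, the kernel of $1\otimes\varepsilon$ on $\Gamma(X)$ is $B^+\Gamma(X)$. We can thus define a graded ring homomorphism
$$\rho_X:\omega(X)\to\omega(X)\otimes H,\qquad \rho_X\big((1\otimes\varepsilon)c\big)=(1\otimes\pi)c\quad\text{for }c\in\Gamma(X).\tag{2}$$
It satisfies $(1\otimes\varepsilon)\rho_X=\mathrm{id}$. It commutes with $F$-correspondences, since these preserve rationality when they act on the first factor.

### 3.2. The group law

For a commutative $\mathbb F$-algebra $\Lambda$, consider the families $g=(g_X)$, indexed by the flag varieties over $F$, of $\Lambda$-algebra automorphisms of $\omega(X)\otimes\Lambda$ that commute with $F$-correspondences of all degrees. We do not require $g_X$ to preserve the grading. These families form a group $\mathcal G(\Lambda)$.

Such a $g$ fixes rational elements, since they are images of $1\in\omega(\operatorname{Spec}F)$ under correspondences. It also satisfies $g_{X\times X'}=g_X\otimes g_{X'}$.

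**Lemma 3.** *The functor $\mathcal G$ is represented by $H$.*

*Proof.* Given an algebra map $x:H\to\Lambda$, let $g^x_X$ be the $\Lambda$-linear extension of $(1\otimes x)\rho_X$. It is invertible because $g_X^x-1$ lowers degrees. So $g^x\in\mathcal G(\Lambda)$.

Conversely, let $g\in\mathcal G(\Lambda)$. The map $\varepsilon\circ g_Y^{-1}:R\to\Lambda$ kills $B^+$, so it induces $x:H\to\Lambda$. Every $c\in\Gamma(X)$ is fixed by $g_X\otimes g_Y$, so
$$(g_X\otimes1)c=(1\otimes g_Y^{-1})c.$$
Applying $1\otimes\varepsilon$ and comparing with (2) gives $g=g^x$.

By symmetry of $Y\times Y$, we have $(\varepsilon\otimes1)\Gamma(Y)=R$. By (2), the map
$$\theta=(\varepsilon\otimes1)\rho_Y:R\to H$$
is therefore surjective. Since $\varepsilon\circ g_Y^x=x\circ\theta$, the family $g^x$ determines $x$. ∎

So $H$ is a Hopf algebra and the $\rho_X$ are coactions. As $\theta$ is surjective, $H$ is spanned by matrix coefficients of the graded map $\rho_Y$. Hence the coproduct is graded. This proves A(1).

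The map $\theta$ kills $B^+R$, so by counting dimensions $\ker\theta=B^+R$.

### 3.3. Invariants are rational

**Lemma 4.**

1. *$R^{\mathcal G}=B$, and $R\cong B\otimes H$ as graded $B$-modules and $H$-comodules.*
2. *$\Gamma(X)=(\omega(X)\otimes R)^{\mathcal G}$. Every homogeneous comodule map between $\omega(X)$ and $R$, in either direction, is induced by an $F$-correspondence.*
3. *If $Y$ is isotropic over $F(X)$, then an element of $\omega(X)$ is rational if and only if it is invariant.*

*Proof.* (1) Choose homogeneous elements $e_1=1,e_2,\dots$ of $R$ whose images under $\theta$ form a basis of $H$. By Nakayama's lemma they generate $R$ over $B$.

We have $\rho_Y(e_j)\equiv1\otimes\theta(e_j)$ modulo $R^+\otimes H$. So the $\rho_Y(e_j)$ form an $R$-basis of $R\otimes H$. If $\sum c_je_j=0$ with $c_j\in R^{\mathcal G}$, applying $\rho_Y$ shows that all $c_j$ vanish. Thus the $e_j$ are independent over $R^{\mathcal G}$ and generate $R$ over its subring $B$. It follows that $R^{\mathcal G}=B$ and that $(e_j)$ is a $B$-basis of $R$.

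Let $\tau:R\to B$ take the coefficient of $e_1$. Then $(\tau\otimes1)\rho_Y:R\to B\otimes H$ is a graded $B$-linear comodule map between free $B$-modules. Modulo $B^+$ it is the isomorphism induced by $\theta$. Hence it is an isomorphism.

(2) The $R$-basis $(\tilde a_i)$ of Lemma 2 is invariant. So the invariants are $\bigoplus R^{\mathcal G}\tilde a_i=\bigoplus B\tilde a_i=\Gamma(X)$.

The degree pairings identify $\omega(X)\otimes R$ with $\operatorname{Hom}(\omega(X),R)$ and with $\operatorname{Hom}(R,\omega(X))$. These identifications are equivariant, because $\mathcal G$ commutes with pullbacks, products and pushforwards. So comodule maps correspond to invariant classes, which are rational.

(3) Choose $c\in\Gamma(X)$ with $(\mathrm{pr}_X)_*c=1$. If $a$ is invariant, then $a\otimes1$ is rational by (2). Hence so is $a=(\mathrm{pr}_X)_*(c\cdot(a\otimes1))$. ∎

The top component of $R$ is one-dimensional and has degree $\dim Y$. By (1), the top components of $H$ and $B$ are also one-dimensional. Denote their degrees by $d$ and $\dim Y-d$.

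### 3.4. Multiplicities

Put $U=U(Y)$. By Lemma 4(2), every degree-zero comodule endomorphism of $\omega(U)$ lifts to $U$. By (U1) it is invertible or nilpotent. So $\omega(U)$ is an indecomposable graded summand of $B\otimes H$.

The lowest-degree elements of a nonzero graded comodule are invariant. Since $H^{\mathcal G}=\mathbb F$, the graded comodule $H$ is indecomposable. By Krull–Schmidt, $\omega(U)$ is a shift of $H$. The shift is zero because $\omega^0(U)\ne0$. This proves A(2).

Now write $M=M'\oplus\bigoplus_iU(i)^{\oplus n_i}$, where $M'$ contains no shift of $U$.

We claim that $\omega(M')$ has no summand that is a shift of $H$. Otherwise, Lemma 4(2) lifts the inclusion and the projection to morphisms $U(i)\to M'\to U(i)$ whose composite acts as the identity on $\omega(U(i))$. This composite is not nilpotent, so it is invertible. Then $U(i)$ is a summand of $M'$, a contradiction.

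The dual Hopf algebra $H^*$ is local. Like every finite-dimensional Hopf algebra, it is Frobenius. Its socle is therefore one-dimensional, spanned by a functional $\ell$ supported on $H^d$. The operator $\int$ is the action of $\ell$.

If $\ell v\neq0$ for a homogeneous element $v$ of a comodule, then $H^*v$ is free of rank one. It is then injective, so it splits off as a shift of $H$. Hence $\int$ vanishes on $\omega(M')$. On $\omega(U(i))$ it has rank one and maps degree $i+d$ onto degree $i$. This proves A(4).

### 3.5. Canonical dimension

Choose $\gamma\in\mathrm{Ch}_d(Y)$ whose class spans the top component of $B$. Some component $Z$ of a cycle representing $\gamma$ satisfies $\deg([Z_K]\cdot b)\neq0$ for some $b\in\mathrm{Ch}^d(Y_K)$. This intersection product is supported on $Z_K$, so $Z_K$ is isotropic. Hence $\mathrm{cdim}_pY\le d$.

Conversely, let $Z\subset Y$ be a closed subvariety that is isotropic over $K$. There is then a correspondence $c:Y\rightsquigarrow Y$ of multiplicity $1$ supported on $Y\times Z$. The comodule endomorphism
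$$c^*:R\to R,\qquad b\mapsto(\mathrm{pr}_1)_*(c\cdot\mathrm{pr}_2^*b)$$
fixes $1$. It vanishes in degrees greater than $\dim Z$, because cycles of such codimension can be moved off $Z_K$.

The kernel of $c^*$ on $1\otimes H\subset R$ contains no nonzero invariant, so it is zero. Thus $d\le\dim Z$. This proves A(3) and completes the proof of Theorem A. ∎

We record a consequence. If $\gamma\in\mathrm{Ch}_d(Y)$ is nonzero in $R$, then for $b\in R^d$,
$$\textstyle\int b\neq0\iff\deg(\gamma b)\neq0.\tag{3}$$
Indeed, both functionals are nonzero, and both vanish on the hyperplane $(B^+R)^d$ of $R^d$.

**Remark.** This section used only (U1) and Lemma 1(1). By [K3], both hold for groups that become inner over a Galois extension of $p$-power degree. So Theorem A holds for their projective homogeneous varieties as well.

## 4. Proof of Theorem B

Assume (1). Then $U(Y)_E=U(Y_E)$. By [K2, Theorem 5.1], $\mathrm{cdim}_pY$ is the largest $i$ such that $\mathbb F(i)$ occurs in $U(Y)$ over a splitting field. This gives (2).

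Now assume (2). Since $G$ is of inner type, its flag varieties over any extension of $F$ are defined over $F$.

**Step 1.** *If a $G$-flag variety $Z$ is isotropic over $E(Y)$, where $Y$ is a $G$-flag variety, then $Z$ is isotropic over $F(Y)$.*

Let $Y'$ be the $G$-flag variety whose standard parabolic subgroup is the intersection of those of $Y$ and $Z$. It has projections $f:Y'\to Y$ and $Y'\to Z$. It has a point over a field exactly when both $Y$ and $Z$ do. So $Y'_E$ and $Y_E$ are equivalent.

The same flag varieties over $E$ are then isotropic over the two fields $E(Y)\subset E(Y')$. Lemma 1(2) identifies the functors $\omega_{Y_E}$ and $\omega_{Y'_E}$. By Lemma 3 it identifies their Hopf algebras, and hence their operators $\int$. By A(3) and the hypothesis, the four varieties $Y$, $Y_E$, $Y'_E$, $Y'$ have the same canonical $p$-dimension $d$.

Choose $\gamma\in\mathrm{Ch}_d(Y)$ and $\gamma'\in\mathrm{Ch}_d(Y')$ that are numerically nonzero over $F(Y)$ and $F(Y')$ respectively. They remain numerically nonzero over larger fields. Choose $b\in\mathrm{Ch}^d(Y_{F(Y)})$ with $\deg(\gamma b)\ne0$.

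By (3) for $Y_E$, we have $\int b\neq0$ in $\omega^0_{Y_E}(Y_E)=\mathbb F$. Hence $\int f^*b=f^*\int b\neq0$. By (3) for $Y'_E$, we get $\deg(\gamma'\cdot f^*b)\neq0$.

The zero-cycle $\gamma'\cdot f^*b$ is defined over $F(Y)$. So $Y'$, and with it $Z$, is isotropic over $F(Y)$.

**Step 2.** By Step 1 and Lemma 1(2), we have $\omega_Y(X)=\omega_{Y_E}(X_E)$ for every product $X$ of $G$-flag varieties. Classes rational over $F$ are rational over $E$. So there is a surjection $H_Y\to H_{Y_E}$, which is compatible with the coactions by their definition (2).

The two algebras have the same top degree, so this surjection is bijective in that degree. The two operators $\int$ therefore coincide.

Let $M$ be an indecomposable summand of the motive of a $G$-flag variety. By A(4), for all $Y$ and $i$, the multiplicity of $U(Y_E)(i)$ in $M_E$ equals that of $U(Y)(i)$ in $M$. By (U2) and (U3), $M_E$ has exactly one indecomposable summand. ∎

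## 5. Proof of Theorem C

Fix a saturated $\mathbf q$. Put $Y=Y_{\mathbf q}$, $K=F(Y)$, $\omega=\omega_Y$ and $H=H_Y$.

### 5.1. The rings

By Lemma 1(1) we may treat one factor at a time. Write $A=A_i$ and $q=q_i$. Then $A_K$ is a matrix algebra over a division algebra $C$ of degree $q$. Let $\mathcal J$ be the tautological bundle of ideals on $\mathrm{SB}_q(A)$. Its fibre $I$ at the $K$-point given by $\eta$ is a simple $A_K$-module.

For later use, we allow $X$ to be the variety of flags of right submodules of $A^{\oplus\nu}$, for any $\nu\geq1$. This is a flag variety of $M_\nu(A)$. Let $\mathcal I_j$ be its tautological successive quotients, of reduced dimensions $\mathbf a=(a_j)$. Put $r=\nu\deg(A)/q$.

By Morita equivalence, $X_K$ parametrizes flags of submodules of $C^r$. Let $\mathbb G_m$ act with distinct weights on the $r$ summands. The Białynicki-Birula decomposition [Br] expresses $M(X_K)$ as the sum of the motives of the fixed components, each shifted by the rank of the positive part of its normal bundle.

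The fixed components are products of $r$ flag varieties of $C$. Since $C$ is division of $p$-power degree, each component is either anisotropic or a single coordinate flag. Coordinate flags exist only if $q$ divides all $a_j$. Otherwise $\omega(X)=0$.

Suppose that $\mathbf a=q\mathbf b$. The tangent weights at a coordinate flag are those of $\mathrm{Fl}(\mathbf b)$, each repeated $\dim_KC=q^2$ times. So $\omega(X)$ has the same graded dimension as $\mathrm{Ch}(\mathrm{Fl}(\mathbf b))$ with degrees multiplied by $q^2$.

Consider the bundles $\mathcal E_j=\mathcal Hom_A(\mathcal I_j,I)$ on $X_K$, of rank $q^2b_j$. Their Chern classes vanish in $\omega(X)$ in degrees not divisible by $q^2$, and $\prod_jc(\mathcal E_j)=1$.

The ring $\mathrm{Ch}(\mathrm{Fl}(\mathbf b))$ is generated by the Chern classes of the dual tautological quotients $T_j^\vee$, subject only to $\prod c(T_j^\vee)=1$. We obtain a ring homomorphism
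$$\psi:\mathrm{Ch}(\mathrm{Fl}(\mathbf b))\to\omega(X),\qquad c_k(T_j^\vee)\mapsto c_{kq^2}(\mathcal E_j).$$

The class of a point of $\mathrm{Fl}(\mathbf b)$ is $\prod_jc_{b_j}(T_j^\vee)^{b_{j+1}+b_{j+2}+\cdots}$. Over a splitting field, $\mathcal E_j=(S_j^\vee)^{\oplus q}$, where the $S_j$ are the tautological quotients on $\mathrm{Fl}(\mathbf a)$. So the image of the point class under $\psi$ becomes $\prod_jc_{a_j}(S_j^\vee)^{a_{j+1}+a_{j+2}+\cdots}$, which has degree $1$.

Every nonzero ideal of $\mathrm{Ch}(\mathrm{Fl}(\mathbf b))$ contains the point class. So $\psi$ is injective, and by comparing dimensions it is bijective.

### 5.2. The coaction

Let $\Phi$ be the variety of flags with all steps equal to $q$. Put $h_j=c_{q^2}(\mathcal E_j)\in\omega(\Phi)$. By the Whitney formula, $\psi$ identifies the pullback $\omega(X)\to\omega(\Phi)$ with the injective pullback from $\mathrm{Fl}(\mathbf b)$ to the complete flag variety. It therefore suffices to compute $\rho(h_j)$.

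The class
$$\tilde h_j=c_{q^2}\big(\mathcal Hom_A(\mathcal I_j,\mathcal J)\big)\in\omega(\Phi)\otimes\omega(\mathrm{SB}_q(A))$$
is rational. Both factors are concentrated in degrees divisible by $q^2$. So $\tilde h_j$ is determined by its restrictions to the two factors through $K$-points. The fibre of $\mathcal I_j$ at a $K$-point is isomorphic to $I$. Hence
$$\tilde h_j=h_j\otimes1+1\otimes y,\qquad y=c_{q^2}\big(\mathcal Hom_A(I,\mathcal J)\big).$$

Up to sign, $y$ is the generator $c_{q^2}(\mathcal Hom_A(\mathcal J,I))$ of the ring $\omega(\mathrm{SB}_q(A))$. Let $z_i$ be the image of $y$ in $H$. By (2),
$$\rho(h_j)=h_j\otimes1+1\otimes z_i.\tag{4}$$

The elements $z_1,\dots,z_m$ generate $H$. They are primitive, by (4) and coassociativity. So there is a surjection of graded Hopf algebras
$$\mathcal P=\mathbb F\big[x_1^{q_1^2},\dots,x_m^{q_m^2}\big]\to H,\qquad x_i^{q_i^2}\mapsto z_i.$$
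This proves C(2). It remains to find the kernel $J$ of this surjection.

A connected primitively generated Hopf algebra is the restricted enveloping algebra of its primitive elements [MM, Theorem 6.11]. So $J$ is generated by homogeneous primitive elements. These have the form $x_\mu^e$, where $e$ is a power of $p$.

### 5.3. A test for relations

Let $X=\prod_i\mathrm{SB}_{q_i}(M_\nu(A_i))$, with $\nu$ larger than the degrees under consideration. Let $I_i$ denote the module $I$ for the algebra $A_i$. Sending a line $L\subset K^\nu$ to the submodule $L\otimes I_i$ defines a morphism
$$\iota:(\mathbb P_K^{\nu-1})^m\to X_K.$$

Identify $x_i$ with the $i$-th hyperplane class. The bundle $\mathcal E_1$ on the $i$-th factor of $X_K$ pulls back to $\mathcal O(1)^{\oplus q_i^2}$. So the $i$-th generator of $\omega(X)$ pulls back to $x_i^{q_i^2}$. Thus $\iota^*$ identifies $\omega(X)$ with $\mathcal P$ in degrees below $\nu$.

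By (4), a primitive element of $\mathcal P$ lies in $J$ exactly when the corresponding element of $\omega(X)$ is invariant. Since $Y$ has a point over $F(X)$, Lemma 4(3) applies. For a power $e<\nu$ of $p$, we obtain
$$x_\mu^e\in J\iff x_\mu^e=\iota^*(\gamma_K)\ \text{ for some }\gamma\in\mathrm{Ch}^e(X).\tag{5}$$

We use the known description of $K_0(X)$ [LSW], [P]. Let $S_i$ be the tautological subbundle on the $i$-th factor of $X_{\bar F}$. The image of $K_0(X)\to K_0(X_{\bar F})$ is the subgroup generated by the classes
$$\operatorname{ind}(A^\lambda)\cdot\big[W_1(S_1^\vee)\otimes\dots\otimes W_m(S_m^\vee)\big],$$
where $W_i$ runs over the homogeneous polynomial representations of $\mathrm{GL}_{q_i}$, and $\lambda_i$ is the degree of $W_i$. Under $\iota^*$ this class becomes
$$\operatorname{ind}(A^\lambda)\prod_i\dim W_i\cdot[\mathcal O(\lambda)].$$

The character $\det W_i$ is a power of $\det$. Evaluating on scalars gives $q_i\mid\lambda_i\dim W_i$. So $q_i/\gcd(q_i,\lambda_i)$ divides $\dim W_i$.

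Write $\lambda_i=kq_i+j$ with $0\le j<q_i$. The representation $\bigwedge^j\otimes\det^k$ has dimension $\binom{q_i}{j}$, whose $p$-part is exactly $q_i/\gcd(q_i,\lambda_i)$. We conclude:

* **(a)** Every element of $\iota^*K_0(X)$ is an integer combination of the classes $w(\lambda)[\mathcal O(\lambda)]$.
* **(b)** For each $\lambda$ there is an integer $u$ prime to $p$ with $u\,w(\lambda)[\mathcal O(\lambda)]\in\iota^*K_0(X)$.

### 5.4. The relations

Modulo $p$, the class in (b) has total Chern class $(1+x_\lambda^{w(\lambda)})^u$. Taking the component of degree $w(\lambda)$ and applying (5), we get
$$x_\lambda^{w(\lambda)}\in J\quad\text{for all }\lambda.\tag{6}$$
In particular, these elements lie in $\mathcal P$. To show that they generate $J$ we need an elementary lemma.

**Lemma 5.** *Let $e$ be a power of $p$. Let $f=(\xi-1)^eg$, where $g\in\mathbb Z[\xi]$ and $p\nmid g(1)$. Then $f$ is not congruent modulo $pe$ to a polynomial in $\xi^p$.*

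*Proof.* Suppose it is. Over $\Lambda=(\mathbb Z/pe)[\zeta]/(\zeta^p-1)$ we then have $f(\zeta\xi)=f(\xi)$.

The ring $\Lambda[\xi]/((\xi-1)^e)$ is local, with maximal ideal $(p,\zeta-1,\xi-1)$. So $g(\zeta\xi)$ is a unit in it. Hence $(\xi-1)^e$ divides $(\xi-\zeta^{-1})^e$ in $\Lambda[\xi]$.

Both polynomials are monic of degree $e$, so they are equal. Comparing coefficients of $\xi^{e-1}$ gives $e\zeta^{-1}=e$. This is false, because $1$ and $\zeta^{-1}$ are linearly independent over $\mathbb Z/pe$. ∎

For a power $e$ of $p$, let $V_e\subset\mathbb F^m$ be the span of the reductions of those $\lambda$ with $w(\lambda)\le e$.

**Claim.** *If $x_\mu^e\in J$, then $\mu\bmod p$ lies in $V_e$.*

Suppose not. Choose $\phi\in\mathbb Z_{\ge0}^m$ that is orthogonal to $V_e$ modulo $p$ and has $p\nmid\phi\cdot\mu$.

By (5), there is an integral cycle $\gamma=\sum n_Z[Z]$ of codimension $e$ on $X$ with $\iota^*\gamma_K\equiv x_\mu^e\pmod p$. The Chern character of $\sum n_Z[\mathcal O_Z]$ is $\gamma$ plus terms of higher codimension. By (a), there are integers $b_\lambda$, almost all zero, such that
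$$\sum_\lambda b_\lambda w(\lambda)\exp\Big(\sum_i\lambda_ix_i\Big)=\iota^*\gamma_K+(\text{terms of degree}>e)$$
over $\mathbb Q$. Since $\nu>e$, we may read this as an identity of power series.

Substitute $x_i=\phi_it$, and put
$$f(\xi)=\sum_\lambda b_\lambda w(\lambda)\,\xi^{\phi\cdot\lambda}\in\mathbb Z[\xi].$$
Then $f(\exp t)=c\,t^e+O(t^{e+1})$, where $c$ is an integer congruent to $(\phi\cdot\mu)^e$ modulo $p$. Thus $f=(\xi-1)^eg$ with $g\in\mathbb Z[\xi]$ and $g(1)=c$ prime to $p$.

If $p\nmid\phi\cdot\lambda$, then $\lambda\notin V_e$. So $w(\lambda)>e$, and therefore $pe\mid w(\lambda)$. Hence $f$ is a polynomial in $\xi^p$ modulo $pe$. This contradicts Lemma 5 and proves the claim.

By minimality of the basis $(\lambda^k)$, the space $V_e$ is spanned by those $\lambda^k$ with $w(\lambda^k)\le e$. Otherwise, exchanging one basis vector would lower $\sum w(\lambda^k)$.

The map $\mu\mapsto x_\mu^e$ is $\mathbb F$-linear. So (6) and the claim show that the $m$ elements $x_{\lambda^k}^{w(\lambda^k)}$ generate $J$.

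Since $H$ is finite-dimensional, these elements form a regular sequence in $\mathcal P$. The Hilbert series of $H$ is therefore
$$\prod_k\big(1-t^{w(\lambda^k)}\big)\Big/\prod_i\big(1-t^{q_i^2}\big).$$
By A(3), its degree is $\mathrm{cdim}_pY$. This proves C(1). ∎

## 6. Generalized Severi–Brauer varieties

*Proof of Theorem D.* Take $m=1$ and $A_1=D$. Each $q=p^l$ with $l\le n$ is saturated, and $w(\lambda)=qp^n$ when $p\nmid\lambda$. By Theorem C,
$$H_{\mathrm{SB}_q(D)}=\mathbb F[z]/(z^r),\qquad\deg z=q^2,\qquad r=p^{n-l}.$$

The comodule attached to $\mathrm{SB}_k(D)$ is zero unless $k=qs$ for an integer $s$. In that case it is the Chow ring of the Grassmannian $\mathrm{Gr}(s,r)$, with degrees multiplied by $q^2$. It has a basis of Schur polynomials $s_\alpha(h_1,\dots,h_s)$, with $\alpha$ in the $s\times(r-s)$ rectangle.

The element $\int s_\alpha$ is the coefficient of $z^{r-1}$ in $s_\alpha(h_1+z,\dots,h_s+z)$. Write $s_\alpha$ as a quotient of alternants. The denominator is invariant under translation. Expanding the numerator by the Cauchy–Binet formula gives Lascoux's identity
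$$s_\alpha(h+z)=\sum_{\beta\subset\alpha}\det\left[\binom{\alpha_a+s-a}{\beta_b+s-b}\right]z^{|\alpha|-|\beta|}\,s_\beta(h).$$
So the matrix of $\int$ with target in degree $q^2j$ is (1). The theorem follows from A(4) and (U2). ∎

*Proof of Corollary E.* (1) By Theorem C, or by [K1], the canonical $p$-dimension of a flag variety of a central simple algebra depends only on the type of the flag and on the $p$-part of the index. So Theorem B applies for every $p$. By [DC, Proposition 3.5], complete decompositions with coefficients in $\mathbb F_p$ remain complete with coefficients in any finite field of characteristic $p$. This gives the general case.

(2) Theorem D shows that the multiplicities are self-similar. Let $D'$ be any central division algebra of degree $p^{n-l}$, over any field. Then the multiplicity of $U_l(p^{2l}j)$ in $M(\mathrm{SB}_{p^k}(D))$ equals the multiplicity of $M(\mathrm{SB}_1(D'))(j)$ in $M(\mathrm{SB}_{p^{k-l}}(D'))$.

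If $p^{k-l}=2$, the latter is always zero, because $M(\mathrm{SB}_2(D'))$ is indecomposable [K1, Theorem 4.2]. If $p^{k-l}>2$, it is positive for $2\le j\le p^{n-l}-p^{k-l}$, by [Zh, §3]. ∎

**Example.** Zhykhovich's decompositions in degrees $8$ and $9$ [Zh, §4] show that $m_j(4,8)$ for $p=2$ and $m_j(3,9)$ for $p=3$ equal $1$ when $2\le j\le7$ and vanish otherwise.

So if $\deg D=16$, the motive $M(\mathrm{SB}_2(D))$ occurs in $M(\mathrm{SB}_8(D))$ with shifts $8,12,16,20,24,28$, once each, and with no other shift. If $\deg D=27$, the motive $U_1$ occurs in $M(\mathrm{SB}_9(D))$ exactly with shifts $18,27,\dots,72$. For $p=2$ and $p=3$, these are the smallest varieties $\mathrm{SB}_{p^k}(D)$ that are not of type 0.

**Poincaré polynomials.** Theorem D also determines the Poincaré polynomial $P(U_k,t)$ of each upper motive over a splitting field. In terms of the Gaussian binomial coefficient,
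$$P(U_k,t)=\binom{p^n}{p^k}_{\!t}-\sum_{l<k}\sum_{j\geq0}m_j\big(p^{k-l},p^{n-l}\big)\,t^{p^{2l}j}\,P(U_l,t).$$
In particular, $P(U_k,t)$ depends only on $p$, $n$ and $k$. It does not depend on the base field or on the exponent of $D$.
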